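\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\bar\lambda}
\newcommand{\dx}{\partial_x}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\bK}{\mathbf K}

\begin{document}

\title[Resonant wave trains and periodic solutions]
{Resonant wave trains, small divisors and shock-free periodic solutions
of quasilinear hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

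\begin{abstract}
We prove that the nondegenerate steady wave trains of weakly nonlinear geometric
optics persist as exact, doubly periodic, classical solutions of a strictly
hyperbolic system $\partial_tU+\dx F(U)=0$, provided that the characteristic speeds
can be tuned. No linearly degenerate field is needed. The theorem applies to every
$3\times3$ system whose three-wave interaction dominates its self-steepening, and to
generic larger systems with this property. It also gives time-periodic planar
vibrations of the nonlinear elastic string with fixed ends, and standing waves in
nonlinear elasticity and isentropic magnetohydrodynamics, near a dense set of
equilibria.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

We construct global classical solutions, periodic in space and time, of strictly
hyperbolic systems
\begin{equation}\label{eq:cl}
\partial_tU+\dx F(U)=0,\qquad U:\R_t\times\R_x\to\R^n,
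\end{equation}
where $F$ is a given smooth flux and $U$ stays near a constant state $\bar U$.

Small periodic disturbances are usually expected to steepen into shocks. For
$n\ge3$, however, two wave families can feed a third by resonance, at the same rate
at which the third one steepens. The formal description is as follows. Let $\bar r_i$
be the eigenvectors of $DF(\bar U)$ and write
$U\approx\bar U+\eps\sum_i\sigma_i\bar r_i$, with $\sigma_i$ constant along the
$i$-th family of straight characteristics. If the speeds are shifted by $\eps c_i$
from exact resonance, then on the slow time scale $t'=\eps t$,
\begin{equation}\label{eq:MR}
\partial_{t'}\sigma_i+\dx\Big(c_i\sigma_i+\tfrac12\Gamma_{iii}\sigma_i^2
+\sum_{j<k,\ j,k\ne i}\Gamma_{ijk}\Pi_i(\sigma_j\sigma_k)\Big)=0 .
\end{equation}
Here $\Gamma_{ijk}$ are the coefficients of $D^2F(\bar U)$ in the eigenbasis, and
$\Pi_i$ averages along the $i$-th characteristics. This is the system of Majda and
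Rosales \cite{MR84}. It has been known since \cite{MRS88,Pe88} that such systems can
have smooth wave trains which never break. But \eqref{eq:MR} is justified only for
times of order $1/\eps$, and the question is whether its wave trains correspond to
solutions of \eqref{eq:cl} that are free of shocks for all time.

In Section \ref{sec:main} we prove that they do, for nondegenerate steady trains
through which all characteristics drift. The result is Theorem \ref{thm:main}. The
difficulty is one of small divisors: inverting a characteristic vector field on the
space-time torus loses a derivative, and there is no dispersion to make up for it. We
keep the rotation numbers of all these fields badly approximable, so that exactly one
derivative is lost. At the frequencies where the symbol of one field is small, the
other fields are elliptic and return that derivative. The linearized problem is then
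Fredholm, and only the linearization of \eqref{eq:MR} can obstruct its inversion.

Section \ref{sec:triad} contains the first application. There is an absolute
constant $\kappa_0>0$ such that \emph{every} $3\times3$ system with
\[
|\Gamma_{111}\Gamma_{222}\Gamma_{333}|<\kappa_0\,|\Gamma_{123}\Gamma_{231}\Gamma_{312}|
\]
has doubly periodic classical solutions of all small amplitudes. The same inequality
gives periodic solutions for $n>3$ under a generic condition on the speeds; see
Corollary \ref{cor:triad}.

In Section \ref{sec:string} we treat standing waves. The model case is the planar
elastic string with fixed ends,
\[
\mathbf y_{tt}=\dx\Big(N(|\mathbf y_x|)\frac{\mathbf y_x}{|\mathbf y_x|}\Big),\qquad
\mathbf y(t,0)=0,\quad \mathbf y(t,\pi)=(\pi\varsigma,0).
\]
Suppose that the tension law $N$ is smooth, with $N,N'>0$, and is not a power law on
any interval. We show that for a dense set of stretches $\varsigma$ the string has
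small time-periodic free vibrations. Corollary \ref{cor:string} covers this case
together with plane elastic waves and isentropic magnetohydrodynamics.

The results have three limitations. The solutions have any prescribed finite
smoothness, but we do not prove that they are $C^\infty$. The periods, and in general
the mean state, are adjusted by the construction. Finally, the theorem does not cover
trains supported by a stationary entropy wave, as in gas dynamics, where the
characteristics of one family do not drift.

\section{The persistence theorem}\label{sec:main}

We first recall what is known. For genuinely nonlinear $2\times2$ systems, small
nonconstant periodic solutions break down \cite{La64} and then decay \cite{GL70}. John
\cite{Jo74} proved breakdown for genuinely nonlinear systems of any size with small
compactly supported data. In that setting the wave families separate, which they never
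do for periodic data. Non-breaking solutions of the gas dynamics version of
\eqref{eq:MR} were found numerically by Majda, Rosales and Schonbek \cite{MRS88} and
explicitly by Pego \cite{Pe88}; see also \cite{SR99}. The approximation \eqref{eq:MR}
was justified on bounded intervals of slow time by Joly, M\'etivier and Rauch
\cite{JMR93} and by Schochet \cite{Sc94}.

Apart from traveling waves of linearly degenerate fields, few exact periodic solutions
are known. Greenberg and Rascle \cite{GR91} found some for a $2\times2$ system with a
specially chosen stress. The closest result is that of Temple and Young \cite{TY23},
who constructed periodic sound waves for the Euler equations. Their waves bifurcate
from a gas at rest with a nonconstant entropy profile, which acts as a fixed
inhomogeneous medium. Here there is no such medium, and all the interacting waves are
unknown. Periodic vibrations of the quasilinear string were studied by formal
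expansions in \cite{KT66}, while the classical existence theory, for instance
\cite{Ra78}, concerns semilinear equations.

We use several standard ideas from small divisor theory. These are Newton's method
with smoothing \cite{Mo66}, the use of reversibility and of free parameters to keep
frequencies fixed \cite{Mo67}, and the straightening of transport operators by
diffeomorphisms of the torus \cite{IPT05,BBM14}.

\subsection{Nondegenerate wave trains}

Let $F$ be $C^\infty$ near $\bar U$, and let $DF$ have distinct real eigenvalues
$\lambda_i(U)$, listed in any order. Choose smooth left and right eigenvectors with
$l_i\cdot r_j=\delta_{ij}$. A bar denotes the value at $\bar U$, and
\[
\Gamma_{ijk}:=\bar l_i\cdot D^2F(\bar U)[\bar r_j,\bar r_k],\qquad
D_i:=\partial_t+\lb_i\dx .
\]

Let $\T=\R^2/\cL$ be a torus with coordinates $(t,x)$ and frequencies
$\ell=(\tau,\xi)\in\cL^*$. We write $\av{f}$ for the mean of $f$ and $\|f\|_s$ for
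its $H^s(\T)$ norm, with $s$ an integer. The words \emph{even} and \emph{odd} refer
to $(t,x)\mapsto(-t,-x)$ unless we say otherwise. We call $\T$ \emph{resonant} if
each of the $n$ lines $\tau+\lb_i\xi=0$ contains a nonzero point of $\cL^*$, and we
assume this throughout the section.

Let $\Pi_i$ be the projection onto the frequencies in the $i$-th line. Then
$\Pi_iD_i=0$, $\Pi_i\Pi_jf=\av f$ for $i\ne j$, and $\Pi_i(fg)=f\Pi_ig$ whenever
$\Pi_if=f$. The symbol of $D_i$ takes its values in a discrete group, so $D_i$ is
invertible on the smooth functions in $\ker\Pi_i$.

Let $\Sigma$ be the space of even $\sigma\in H^2(\T;\R^n)$ with $\av{\sigma}=0$ and
$\Pi_i\sigma_i=\sigma_i$ for all $i$. For $(\sigma,c)\in\Sigma\times\R^n$ put
\begin{gather*}
E_i(\sigma,c):=c_i\sigma_i+\tfrac12\Gamma_{iii}\big(\sigma_i^2-\av{\sigma_i^2}\big)
+\sum_{j<k,\ j,k\ne i}\Gamma_{ijk}\Pi_i(\sigma_j\sigma_k),\\
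a_i:=c_i+\Gamma_{iii}\sigma_i,\qquad \rho_i(\sigma,c):=\av{1/a_i}^{-1}.
\end{gather*}

\begin{definition}
The pair $(\sigma,c)$ is a \emph{wave train} if $E(\sigma,c)=0$ and no $a_i$ vanishes
at any point. The numbers $\rho_i\neq0$ are its \emph{drifts}. The train is
\emph{nondegenerate} if the differential of $(E,\rho)$ at $(\sigma,c)$ is injective on
$\Sigma\times\R^n$.
\end{definition}

The definition involves only the coefficients $\Gamma_{iii}$ and those
$\Gamma_{ijk}=\Gamma_{ikj}$ with three distinct indices. It makes sense for any array
of such numbers.

\begin{lemma}\label{lem:trains}
\textup{(i)} Wave trains are $C^\infty$.

\textup{(ii)} If $(\sigma,c)$ is a nondegenerate train for $\Gamma$, then every array
close to $\Gamma$ has a unique train close to $(\sigma,c)$ with the same drifts, and
that train is nondegenerate.

\textup{(iii)} Let $A_i,C_i\ne0$, and let $(\hat\sigma,\hat c)$ be a nondegenerate
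train for the array
\begin{equation}\label{eq:scale}
G_{ijk}:=\Gamma_{ijk}\frac{A_jA_k}{C_iA_i}.
\end{equation}
Then $\sigma_i=A_i\hat\sigma_i$, $c_i=C_i\hat c_i$ is a nondegenerate train for $\Gamma$.
\end{lemma}

\begin{proof}
Let $i,j,k$ be distinct. A vector $\ell$ in the $i$-th line is in exactly one way a
sum $\ell'+\ell''$ of vectors in the $j$-th and $k$-th lines, and the three lengths
are comparable. Hence
\begin{equation}\label{eq:smoothing}
\|\Pi_i(\sigma_j\sigma_k)\|_{2s}\le C_s\|\sigma_j\|_s\|\sigma_k\|_s .
\end{equation}
If a train lies in $H^s$ with $s\ge2$, it follows that
$c_i\sigma_i+\frac12\Gamma_{iii}\sigma_i^2\in H^{2s}$. Since $a_i\neq0$, this
quadratic function has a smooth inverse on the range of $\sigma_i$. So
$\sigma\in H^{2s}$, and (i) follows.

The map $h\mapsto a_ih-\av{a_ih}$ is invertible on the $i$-th factor of $\Sigma$,
because $\av{1/a_i}\ne0$. By \eqref{eq:smoothing}, the other terms in the
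differential of $(E,\rho)$ are compact. This differential is therefore Fredholm of
index zero on $\Sigma\times\R^n$, and it is invertible at a nondegenerate train. The
implicit function theorem gives (ii). The substitution in (iii) multiplies $E_i$ by
$C_iA_i$, and multiplies $a_i$ and $\rho_i$ by $C_i$.
\end{proof}

To realize the shifts $c_i$ we must be able to move the $n$ speeds independently. We
may move the base state, and we may change $(t,x)$ linearly, which acts on speeds by a
M\"obius map.

\begin{definition}
A \emph{tuning} is a smooth family of states $U_p$ and of M\"obius maps
$M_p(\lambda)=(\mathsf a_p\lambda+\mathsf b_p)/(\mathsf d_p\lambda+1)$, defined for
small $p\in\R^n$, such that $U_0=\bar U$, $M_0=\mathrm{id}$ and
\[
M_p\big(\lambda_i(U_p)\big)=\lb_i+p_i,\qquad 1\le i\le n.
\]
\end{definition}

\begin{thm}[Persistence of wave trains]\label{thm:main}
Let $(\sigma,c)$ be a nondegenerate wave train on a resonant torus $\T$, let
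$(U_p,M_p)$ be a tuning, and let $m\ge1$. For every sufficiently small $\eps>0$ there
are $p=\eps c+o(\eps)$ and $V\in C^m(\T;\R^n)$ with
\[
\av V=U_p,\qquad
\Big\|V-U_p-\eps\sum_i\sigma_i\bar r_i\Big\|_{C^m}=o(\eps),
\]
such that $U(t,x):=V(t+\mathsf d_px,\ \mathsf b_pt+\mathsf a_px)$ is a classical
solution of \eqref{eq:cl} on $\R^2$.
\end{thm}

By the chain rule, $U$ solves \eqref{eq:cl} exactly when
\begin{equation}\label{eq:char}
l_i(V)\cdot\big(\partial_t+M_p(\lambda_i(V))\,\dx\big)V=0,\qquad 1\le i\le n.
\end{equation}
We solve this system in the rest of the section. From now on the given train is
denoted by $(\sigma,c^0)$, and $a_i,\rho_i$ refer to it. The constants in $\lesssim$
may depend on $F$, $\T$, the train, the tuning and the Sobolev index. They do not
depend on $\eps$ or on the unknowns.

\subsection{Small divisors and an approximate solution}

We first choose the mean speeds of the characteristics.

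\begin{lemma}\label{lem:div}
For small $\eps$ there are $\rho_i^\eps=\rho_i+O(\eps)$ such that the numbers
$\nu_i:=\lb_i+\eps\rho_i^\eps$ satisfy
\begin{equation}\label{eq:div}
\frac{\eps}{|\tau+\nu_i\xi|}\lesssim\eps|\ell|+\frac1{|\ell|},
\qquad \ell=(\tau,\xi)\in\cL^*\setminus\{0\}.
\end{equation}
\end{lemma}

\begin{proof}
Take a basis $\ell'=(\tau',\xi')$, $\ell''=(\tau'',\xi'')$ of $\cL^*$ with $\ell'$ in
the $i$-th line. Then $\xi'\ne0$ and $\tau''+\lb_i\xi''\ne0$. For
$\ell=a\ell'+b\ell''$ we have
\[
\tau+\nu_i\xi=\eps\rho_i^\eps\xi'(a+b\omega),\qquad
\omega=\frac{\tau''+\lb_i\xi''}{\eps\rho_i^\eps\xi'}+\frac{\xi''}{\xi'} .
\]
So $|\omega|$ is comparable to $1/\eps$, and a change of size $O(\eps)$ in
$\rho_i^\eps$ moves $\omega$ by one unit. Choose $\rho_i^\eps=\rho_i+O(\eps)$ so that
$\omega\in\Z+\sqrt2$.

If $b=0$, then $|\tau+\nu_i\xi|\gtrsim\eps|\ell|$. If $b\ne0$ and
$|a|\le|b\omega|/2$, then $|\tau+\nu_i\xi|\gtrsim1$. In the remaining case
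$|\ell|\gtrsim|b|/\eps$ and
$|a+b\omega|\ge\operatorname{dist}(b\sqrt2,\Z)\ge1/(4|b|)$. Hence
$|\tau+\nu_i\xi|\gtrsim\eps/|b|\gtrsim1/|\ell|$.
\end{proof}

The changes of variables that straighten the characteristics will be among the
unknowns. The full unknown is $z=(v,\zeta,c)$, where $v:\T\to\R^n$ is even with mean
zero, $\zeta:\T\to\R^n$ is odd, and $c\in\R^n$. We use the norms
\[
\tn z_s:=|c|+\sum_i\Big(\|v_i\|_s+\|\zeta_i\|_s
+\eps^{-1}\|D_iv_i\|_s+\eps^{-1}\|D_i\zeta_i\|_s\Big).
\]
Set $V:=U_{\eps c}+\eps\sum_jv_j\bar r_j$ and
\[
J_i:=1+\dx\zeta_i,\qquad
\alpha_i:=\frac{\rho_i^\eps-\eps^{-1}D_i\zeta_i}{J_i},\qquad
X_i:=D_i+\eps\alpha_i\dx .
\]
Then $X_i(x+\zeta_i)=\nu_i$. If $J_i>0$, the map $\Psi_i(t,x):=(t,x+\zeta_i(t,x))$ is
an odd diffeomorphism of $\T$, with Jacobian $J_i$, which carries $X_i$ to
$\partial_t+\nu_i\dx$.

Define smooth functions $\Theta_{ij}$ and $\beta_i$ of $(\eps,v,c)$ by
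\[
L_{ij}:=l_i(V)\cdot\bar r_j=\delta_{ij}+\eps\Theta_{ij},\qquad
M_{\eps c}(\lambda_i(V))=\lb_i+\eps\beta_i .
\]
Let $\cP(z):=(\mathcal F,\mathcal G)$, where
\begin{equation}\label{eq:P}
\mathcal F_i:=\eps^{-2}l_i(V)\cdot X_iV
=\eps^{-1}D_iv_i+\alpha_i\dx v_i+\sum_j\Theta_{ij}X_iv_j,\qquad
\mathcal G_i:=\alpha_i-\beta_i .
\end{equation}
Here $\mathcal F$ is odd and $\mathcal G$ is even. A zero of $\cP$ solves
\eqref{eq:char} with $p=\eps c$.

Differentiating the identity $l_iDF=\lambda_il_i$ gives, at $\eps=0$,
\[
\beta_i=c_i+\sum_k\Gamma_{iik}v_k,\qquad
(\lb_i-\lb_j)\Theta_{ij}=\sum_k\Gamma_{ijk}v_k+e_{ij}\cdot c\quad(j\ne i),
\]
with constant vectors $e_{ij}$. For $(v,c)\in\Sigma\times\R^n$ put
\[
\mathcal N_i(v,c):=\beta_i(0,v,c)\,\dx v_i
+\sum_j(\lb_i-\lb_j)\Theta_{ij}(0,v,c)\,\dx v_j .
\]
This is the $x$-derivative of
$c_iv_i+\frac12\sum_{j,k}\Gamma_{ijk}v_jv_k+\sum_{j\ne i}(e_{ij}\cdot c)v_j$. For
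$j\ne i$ we have $\Pi_iv_j=\Pi_i(v_iv_j)=0$, and $\Pi_i(v_j^2)$ is constant.
Therefore
\begin{equation}\label{eq:proj}
\Pi_i\mathcal N_i(v,c)=\dx E_i(v,c)\qquad\text{on }\Sigma\times\R^n .
\end{equation}

Since $\rho_i/a_i$ is positive with mean one, there is a unique odd
$\zeta_i^0=\Pi_i\zeta_i^0$ with $1+\dx\zeta_i^0=\rho_i/a_i$. Define
$\tilde v_i,\tilde\zeta_i\in\ker\Pi_i$ by
\[
D_i\tilde v_i=-\mathcal N_i(\sigma,c^0),\qquad
D_i\tilde\zeta_i=-\frac{\rho_i}{a_i}\sum_{k\ne i}\Gamma_{iik}\sigma_k .
\]
Both right sides lie in $\ker\Pi_i$, the first by \eqref{eq:proj}. Put
$z^\eps:=(\sigma+\eps\tilde v,\ \zeta^0+\eps\tilde\zeta,\ c^0)$. At $z^\eps$ we have
$\alpha_i=\beta_i(0,\sigma,c^0)+O(\eps)$ and
$X_iv_j=(\lb_i-\lb_j)\dx\sigma_j+O(\eps)$ in every $C^s$. Hence
\begin{equation}\label{eq:approx}
\tn{z^\eps}_s\lesssim1,\qquad \|\cP(z^\eps)\|_s\lesssim\eps\qquad\text{for all }s.
\end{equation}

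\subsection{Averaging along transversal characteristics}

In this subsection and the next, $z$ is smooth and satisfies
\begin{equation}\label{eq:ball}
\tn{z-z^\eps}_{\mu+6}\le\eta,\qquad\text{and we write}\quad Z_s:=1+\tn z_{s+\mu}.
\end{equation}
The integer $\mu\ge6$ counts lost derivatives. It will be increased finitely many
times, independently of $s$, $m$ and $\eps$. We take $\eta$ and $\eps$ so small that
the $J_i$ are bounded below and $L$ is close to the identity. Note that
$Z_s\lesssim1$ for $s\le6$.

A \emph{coefficient} is a smooth function $b$ on $\T$, depending on $z$ and $\eps$,
with $\|b\|_{C^s}\lesssim Z_s$ for all $s\geq0$. The functions $v_i$, $\zeta_i$ and
$\alpha_i$ are coefficients. So are derivatives and smooth functions of coefficients,
and their compositions with $\Psi_i^{\pm1}$. Moreover,
\begin{equation}\label{eq:tame}
\|bf\|_s\lesssim\|f\|_s+Z_s\|f\|_0,\qquad
\|f\circ\Psi_i^{\pm1}\|_s\lesssim\|f\|_s+Z_s\|f\|_1 .
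\end{equation}
These are the usual tame estimates, which follow from the chain rule and
interpolation; see \cite[Part II.2]{Ha82}.

Let $\tilde T_i$ be the Fourier multiplier $\eps(\partial_t+\nu_i\dx)^{-1}$, defined
to be zero on constants. Put $T_if:=\big(\tilde T_i(f\circ\Psi_i^{-1})\big)\circ\Psi_i$.
This operator exchanges even and odd functions, and
\begin{equation}\label{eq:TX}
X_iT_if=T_iX_if=\eps\big(f-\av{J_if}\big).
\end{equation}
For odd $f$ we have $\av{J_if}=0$.

Each $T_i$ loses one derivative. The next lemma shows that a product of two different
ones loses none. As in velocity averaging \cite{GLPS88,TT07}, the gain comes from
dividing by a transport symbol away from its zero set. We carry this out by writing
$\dx$ in terms of two characteristic fields, a device that goes back to \cite{La64}.

\begin{lemma}\label{lem:avg}
For $s\ge1$,
\begin{equation}\label{eq:T1}
\|T_if\|_s\lesssim\eps\|f\|_{s+1}+\|f\|_{s-1}+Z_s\|f\|_2 .
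\end{equation}
In particular, $T_i$ maps coefficients to coefficients. If $i\ne j$, $b$ is a
coefficient, $f$ is odd and $s\ge3$, then
\begin{equation}\label{eq:T2}
\|T_i(b\,T_jf)\|_s\lesssim\eps\|f\|_s+\|f\|_{s-2}+Z_s\|f\|_3 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:div}, $\|\tilde T_if\|_s\lesssim\eps\|f\|_{s+1}+\|f\|_{s-1}$. Together
with \eqref{eq:tame} this gives \eqref{eq:T1}.

For \eqref{eq:T2} we may assume that $f$ is smooth. Put $u=T_jf$, so that
$X_ju=\eps f$. Change variables by $\Psi_i$, keeping the same names for the functions.
Then $X_i$ becomes $X:=\partial_t+\nu_i\dx$, $T_i$ becomes $T:=\tilde T_i$, and $X_j$
becomes $X+\psi\dx$, where
\[
\psi=\big[(\lb_j-\lb_i+\eps\alpha_j-\eps\alpha_i)J_i\big]\circ\Psi_i^{-1}.
\]
By strict hyperbolicity, $\psi$ is bounded away from zero. So $q:=b/\psi$ and
$b':=\dx b+Xq$ are coefficients. From $\psi\dx u=\eps f-Xu$ we get
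\[
\dx(bu)=\eps qf-X(qu)+b'u .
\]
Since $T$ commutes with $\dx$ and $X$,
\[
\dx T(bu)=\eps T(qf)-\eps\big(qu-\av{qu}\big)+T(b'u),\qquad
XT(bu)=\eps\big(bu-\av{bu}\big).
\]
The function $T(bu)$ has mean zero, so these two derivatives control it:
\[
\|T(bu)\|_s\lesssim\eps\|f\|_s+\|u\|_{s-1}+Z_s(\|f\|_0+\|u\|_0)+\|T(b'u)\|_{s-1}.
\]
Apply this inequality once more, with $b'$ and $s-1$ in place of $b$ and $s$. The last
term becomes $\|T(b''u)\|_{s-2}\lesssim\|b''u\|_{s-1}$, where $b''$ is a coefficient.
Thus
\[
\|T(bu)\|_s\lesssim\eps\|f\|_s+\|u\|_{s-1}+Z_s(\|f\|_0+\|u\|_0).
\]
By \eqref{eq:tame}, returning to the original variables adds at most a multiple of
$Z_s(\|f\|_1+\|u\|_1+\|T(bu)\|_1)\lesssim Z_s\|f\|_3$. It remains to bound
$\|u\|_{s-1}$ by \eqref{eq:T1}.
\end{proof}

\subsection{The linearized equations}

\begin{prop}\label{prop:lin}
There is $\eta>0$ with the following property. Let $\bar s\ge4$, let $\eps$ be small
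depending on $\bar s$, and let $z$ be smooth and satisfy \eqref{eq:ball}. Then for
smooth odd $f$ and smooth even $g$, the equation $\cP'(z)\dot z=(f,g)$ has a unique
solution with $\tn{\dot z}_{\bar s}<\infty$, and
\begin{equation}\label{eq:inverse}
\tn{\dot z}_s\lesssim\|(f,g)\|_{s+\mu}+Z_s\|(f,g)\|_\mu,\qquad 0\le s\le\bar s .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: reduction.}
A dot denotes the variation in the direction $\dot z=(\dot v,\dot\zeta,\dot c)$. Thus
$\dot\beta_i$ and $\dot\Theta_{ij}$ are linear in $(\dot v,\dot c)$ and contain no
derivatives. Since $\dot\alpha_i=-X_i\dot\zeta_i/(\eps J_i)$, the equation
$\dot{\mathcal G}_i=g_i$ reads
\begin{equation}\label{eq:zeta}
X_i\dot\zeta_i=-\eps J_i(\dot\beta_i+g_i).
\end{equation}
By \eqref{eq:TX}, it is solvable if and only if $\av{J_i^2(\dot\beta_i+g_i)}=0$. Its
unique odd solution is then $\dot\zeta_i=-T_i\big(J_i(\dot\beta_i+g_i)\big)$.
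Substituting $\dot\alpha_i=\dot\beta_i+g_i$ into $\dot{\mathcal F}_i=f_i$ leaves the
following problem for an even $\dot v$ and $\dot c\in\R^n$:
\begin{gather}
\eps^{-1}D_i\dot v_i+\alpha_i\dx\dot v_i
+\sum_j\big(\Theta_{ij}X_i\dot v_j+\dot\Theta_{ij}X_iv_j\big)
+(\dot\beta_i+g_i)(L\dx v)_i=f_i,\label{eq:lin}\\
\av{\dot v_i}=0,\qquad \av{J_i^2\dot\beta_i}=-\av{J_i^2g_i}.\label{eq:side}
\end{gather}
The terms of \eqref{eq:lin} that differentiate $\dot v$ add up to
$\eps^{-1}X_i(L\dot v)_i-\sum_j(X_i\Theta_{ij})\dot v_j$. So \eqref{eq:lin} has the form
\[
\eps^{-1}X_i(L\dot v)_i+\sum_j b^0_{ij}(L\dot v)_j+\mathbf b^0_i\cdot\dot c
=f_i-g_i(L\dx v)_i .
\]
The $b^0_{ij}$ and the entries of $\mathbf b^0_i$ are coefficients. They are odd,
because each of their terms is an even function times a first derivative of $v$.

Hence $T_ib^0_{ii}$ is an even coefficient with $X_iT_ib^0_{ii}=\eps b^0_{ii}$. We
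remove the diagonal terms by setting $h_i:=\exp(T_ib^0_{ii})\,(L\dot v)_i$. This gives
\[
\eps^{-1}X_ih_i+\sum_{j\ne i}b_{ij}h_j+\mathbf b_i\cdot\dot c
=\hat f_i:=\exp(T_ib^0_{ii})\big(f_i-g_i(L\dx v)_i\big),
\]
again with odd coefficients. By \eqref{eq:TX}, this equation holds if and only if
\begin{equation}\label{eq:integral}
h_i+(Kh)_i+T_i(\mathbf b_i\cdot\dot c)-k_i=T_i\hat f_i,\qquad
(Kh)_i:=\sum_{j\ne i}T_i(b_{ij}h_j),
\end{equation}
for some constant $k_i$, and then $k_i=\av{J_ih_i}$.

Let $Y^s$ be the space of triples $y=(h,\dot c,k)$ with $h\in H^s$ even and
$\dot c,k\in\R^n$. We write \eqref{eq:integral}, together with the $2n$ scalar
conditions \eqref{eq:side}, as
\[
(I+\bK)y=y_0,\qquad \bK y=(Kh,0,0)+Ry .
\]
Here $y_0$ is smooth, and $R$ has finite rank with $\|Ry\|_s\lesssim Z_s\|y\|_0$. For
solutions and $s\le4$, the norm $\|y\|_s$ is comparable to $\|\dot v\|_s+|\dot c|$.

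\smallskip
\emph{Step 2: high frequencies.}
By \eqref{eq:T1}, $\bK$ maps $Y^{s+1}$ into $Y^s$. Every term of $K^2h$ has the form
$T_i(b_{ij}T_j(b_{jl}h_l))$ with $i\ne j$. So \eqref{eq:T2} gives
\begin{equation}\label{eq:K2}
\|\bK^2y\|_s\lesssim\eps\|y\|_s+\|y\|_{s-2}+Z_s\|y\|_3,\qquad s\ge3 .
\end{equation}
A solution satisfies $y=\bK^2y+(I-\bK)y_0$. Suppose that $y\in Y^s$ with
$4\le s\le\bar s+3$. For small $\eps$ we can absorb the first term on the right of
\eqref{eq:K2}, and we absorb the second by interpolation. This yields
\begin{equation}\label{eq:high}
\|y\|_s\lesssim\|(f,g)\|_{s+2}+Z_s\big(\|y\|_3+\|(f,g)\|_4\big).
\end{equation}

\smallskip
\emph{Step 3: low frequencies.}
We claim that, for small $\eta$ and $\eps$, every solution in $Y^4$ satisfies
\begin{equation}\label{eq:low}
\|y\|_4\lesssim\|(f,g)\|_6 .
\end{equation}
If not, there is a sequence of solutions along which
\[
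\eps\to0,\qquad \tn{z-z^\eps}_{\mu+6}\to0,\qquad \|(f,g)\|_6\to0,\qquad
\|\dot v\|_4+|\dot c|=1 .
\]
Along a subsequence, $(\dot v,\dot c)$ converges in $H^3\times\R^n$ to some
$(\dot\sigma,\dot c^0)$. The limit is nonzero by \eqref{eq:high} with $s=4$.
Multiplying \eqref{eq:lin} by $\eps$ shows that $D_i\dot\sigma_i=0$. Hence
$\dot\sigma\in\Sigma$.

Along the sequence we have $v\to\sigma$ in $C^1$ and $c\to c^0$. Also
$J_i\to\rho_i/a_i$ and $\alpha_i\to\beta_i(0,\sigma,c^0)$ uniformly. Thus, in $L^2$,
\[
X_iv_j\to(\lb_i-\lb_j)\dx\sigma_j,\qquad
X_i\dot v_j\to(\lb_i-\lb_j)\dx\dot\sigma_j .
\]
Apply $\Pi_i$ to \eqref{eq:lin}. This removes the first term, and the other terms
converge to $\Pi_i\,d\mathcal N_i(\sigma,c^0)[\dot\sigma,\dot c^0]$. By
\eqref{eq:proj}, we obtain $\dx\,dE_i[\dot\sigma,\dot c^0]=0$. The function
$dE_i[\dot\sigma,\dot c^0]$ has mean zero and frequencies in the $i$-th line, so it
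vanishes.

For $j\ne i$ we have $\av{a_i^{-2}\dot\sigma_j}=\av{a_i^{-2}\Pi_i\dot\sigma_j}=0$. The
limit of the second condition in \eqref{eq:side} is therefore
\[
0=\rho_i^2\av{a_i^{-2}(\dot c^0_i+\Gamma_{iii}\dot\sigma_i)}
=d\rho_i[\dot\sigma,\dot c^0].
\]
This contradicts nondegeneracy and proves \eqref{eq:low}. In particular, $I+\bK$ is
injective on $Y^4$.

\smallskip
\emph{Step 4: existence.}
Fix $z$ and $\eps$, and put $s=\bar s+3$. Let $S_N$ be the truncation to frequencies
$|\ell|\le N$, acting as the identity on the finite-dimensional components. By
\eqref{eq:K2}, if $\eps$ is small depending on $\bar s$ and $N$ is large depending on
$z$, then $\bK^2(I-S_N)$ has norm at most $\frac12$ on both $Y^s$ and $Y^{s-1}$. The
operator $\bK^2S_N$ has finite rank and smooth range.

This has two consequences. First, the essential spectral radius of $\bK^2$ on $Y^s$ is
less than one. So the generalized kernel $\mathcal E$ of $I-\bK^2$ in $Y^s$ is
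finite-dimensional, and $Y^s=(I-\bK^2)Y^s+\mathcal E$. Second, the Neumann series of
$\bK^2(I-S_N)$ shows that if $y\in Y^{s-1}$ and $(I-\bK^2)y\in Y^s$, then $y\in Y^s$.
So $\mathcal E$ is also the generalized kernel in $Y^{s-1}$, and hence
$\bK\mathcal E\subset\mathcal E$.

By Step 3, $I+\bK$ is a bijection of $\mathcal E$. We can therefore write
$y_0=(I-\bK^2)y_1+(I+\bK)y_2$ with $y_1\in Y^s$ and $y_2\in\mathcal E$. Then
$y=(I-\bK)y_1+y_2\in Y^{\bar s+2}$ solves $(I+\bK)y=y_0$.

Finally, \eqref{eq:high} and \eqref{eq:low} give
\[
\|y\|_{s+2}\lesssim\|(f,g)\|_{s+4}+Z_{s+2}\|(f,g)\|_6,\qquad 2\le s\le\bar s .
\]
This bounds $\dot c$, $\|\dot v\|_{s+2}$ and, by \eqref{eq:T1},
$\|\dot\zeta\|_{s+1}$. The quantities $\eps^{-1}D_i\dot v_i$ and
$\eps^{-1}D_i\dot\zeta_i$ are then bounded in $H^s$ directly from \eqref{eq:lin} and
\eqref{eq:zeta}. After a last increase of $\mu$ we obtain \eqref{eq:inverse}.
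\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:P}, $\cP(z)$ is a smooth pointwise function of $\eps$, $\rho^\eps$, $c$,
$v$, $\nabla v$, $\dx\zeta$, $\eps^{-1}D_iv_i$ and $\eps^{-1}D_i\zeta_i$. So if $z$
and $z+\dot z$ satisfy \eqref{eq:ball}, then, uniformly in $\eps$,
\begin{gather*}
\|\cP(z)\|_s\lesssim1+\tn z_{s+1},\qquad
\|\cP'(z)\dot z\|_\mu\lesssim\tn{\dot z}_{\mu+1},\\
\|\cP(z+\dot z)-\cP(z)-\cP'(z)\dot z\|_\mu\lesssim\tn{\dot z}_{\mu+1}^2 .
\end{gather*}
The bound on $\cP'(z)\dot z$ extends to all $\dot z$ by linearity. Let
$d:=\max(\mu+6,m+2)$ and $\bar s:=9d+6$. Start from $z_0=z^\eps$ and define
\[
\cP'(z_k)\dot z_k=-\cP(z_k),\qquad z_{k+1}=z_k+S_{N_k}\dot z_k,\qquad
N_{k+1}=N_k^{3/2}.
\]
Each $z_k$ is smooth. Put $e_k:=\|\cP(z_k)\|_\mu$ and $B_k:=1+\tn{z_k}_{\bar s+d}$.
While the iterates satisfy \eqref{eq:ball}, Proposition \ref{prop:lin} gives
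$\tn{\dot z_k}_0\lesssim e_k$ and $\tn{\dot z_k}_{\bar s}\lesssim B_k$. Hence
\[
\tn{z_{k+1}-z_k}_d\lesssim N_k^de_k,\qquad B_{k+1}\lesssim N_k^dB_k,\qquad
e_{k+1}\lesssim N_k^{2d}e_k^2+N_k^{d-\bar s}B_k .
\]
By \eqref{eq:approx}, $e_0\le C\eps$ and $B_0\le C$. Take $N_0:=(C\eps)^{-1/(4d+2)}$,
which tends to infinity as $\eps\to0$. We claim that, for small $\eps$,
\[
e_k\le N_k^{-4d-2},\qquad B_k\le N_k^{2d+2}\qquad\text{for all }k.
\]
This holds for $k=0$. If it holds up to $k$, then
$\tn{z_{k+1}-z^\eps}_d\lesssim\sum_jN_j^{-3d-2}=o(1)$, so $z_{k+1}$ satisfies
\eqref{eq:ball}. Moreover $e_{k+1}\lesssim N_k^{-6d-4}$ and
$B_{k+1}\lesssim N_k^{3d+2}$. Each of these is better than required by a factor
$N_k$, which absorbs the constants. This proves the claim.

So $z_k$ converges in $\tn\cdot_d$ to a zero $z$ of $\cP$ with
$\tn{z-z^\eps}_d=o(1)$. Since $H^d\subset C^m$, the theorem follows with $p=\eps c$.
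\end{proof}

\section{Conservation laws with a strongly resonant triad}\label{sec:triad}

We now look for wave trains carried by three families, labeled $1,2,3$. Put
\[
\ell_i=\xi_i(-\lb_i,1),\qquad
(\xi_1,\xi_2,\xi_3)=(\lb_2-\lb_3,\ \lb_3-\lb_1,\ \lb_1-\lb_2).
\]
Then $\ell_1+\ell_2+\ell_3=0$. Take $\cL^*=\Z\ell_1+\Z\ell_2$. For $i\ge4$, the $i$-th
line is spanned by $\ell_1+\chi_i(\bar U)\ell_2$, where $\chi_i$ is the cross-ratio
\[
\chi_i:=\frac{(\lambda_3-\lambda_2)(\lambda_i-\lambda_1)}
{(\lambda_3-\lambda_1)(\lambda_i-\lambda_2)} .
\]
So the torus is resonant when $\chi_4(\bar U),\dots,\chi_n(\bar U)$ are rational.

Consider first three families alone, with the array $G_{123}=G_{231}=G_{312}=-2$ and
$G_{iii}=\delta_i$. In the phases $\varphi_i=\ell_i\cdot(t,x)$, which satisfy
$\varphi_1+\varphi_2+\varphi_3=0$, this problem depends only on
$(\delta_1,\delta_2,\delta_3)$. When all $\delta_i$ vanish, it has the train
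$\hat\sigma_i=\cos\varphi_i$, $\hat c_i=1$, because
$2\Pi_i(\cos\varphi_j\cos\varphi_k)=\cos\varphi_i$.

This train is nondegenerate. Indeed $\rho_i=\hat c_i$, so an element
$(\dot\sigma,\dot c)$ of the kernel has $\dot c=0$ and
$\dot\sigma_i=2\Pi_i(\dot\sigma_j\cos\varphi_k+\dot\sigma_k\cos\varphi_j)$. It follows
that $\dot\sigma_i=x_i\cos\varphi_i$, where
\begin{equation}\label{eq:three}
x_1=x_2+x_3,\qquad x_2=x_3+x_1,\qquad x_3=x_1+x_2 .
\end{equation}
The only solution is $x=0$. By Lemma \ref{lem:trains}(ii), there is an absolute
$\delta_0>0$ such that a nondegenerate train with $\hat\sigma\ne0$ exists whenever all
$|\delta_i|<\delta_0$.

Put $\kappa_0:=\delta_0^3/8$. Return to \eqref{eq:cl}, and assume that the torus is
resonant and that
\begin{equation}\label{eq:strong}
|\Gamma_{111}\Gamma_{222}\Gamma_{333}|<\kappa_0\,|\Gamma_{123}\Gamma_{231}\Gamma_{312}| .
\end{equation}
This condition does not depend on the normalization of the eigenvectors. In
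\eqref{eq:scale}, take $A_1,A_2,A_3>0$ with product one, and put
$C_i=-\Gamma_{ijk}A_jA_k/(2A_i)$ for $\{i,j,k\}=\{1,2,3\}$. Then $G_{ijk}=-2$ and
$G_{iii}=-2A_i^3\Gamma_{iii}/\Gamma_{ijk}$. By \eqref{eq:strong}, the $A_i$ can be
chosen so that $|G_{iii}|<\delta_0$ for $i=1,2,3$.

For $i\ge4$ take $A_i=\theta$ and $C_i=\theta^{-2}$. Every entry of $G$ with an index
greater than $3$ is then $O(\theta)$. For the limiting array at $\theta=0$, we extend
the three-wave train by $\hat\sigma_i=0$ and $\hat c_i=1$, and the extension is
nondegenerate. For small $\theta$, Lemma \ref{lem:trains} now gives a nondegenerate
train for $\Gamma$ with $\sigma\ne0$. Once a tuning is supplied, we arrive at the
following result.

\begin{cor}\label{cor:triad}
Let $n\ge3$ and $m\ge1$. Suppose that \eqref{eq:cl} is strictly hyperbolic at $U_*$
and that three of its families satisfy \eqref{eq:strong} there.

\textup{(i)} If $n=3$, or if $d\chi_4,\dots,d\chi_n$ are linearly independent at
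$U_*$, then every $C^m(\R^2)$-neighborhood of $U_*$ contains a nonconstant solution of
\eqref{eq:cl} that is periodic with respect to a lattice in $\R^2$. For $n=3$ there is
such a solution with mean $U_*$ and amplitude of order $\eps$ for every small $\eps$.

\textup{(ii)} If $d\lambda_1,\dots,d\lambda_n$ are linearly independent at $U_*$, then
every such neighborhood contains a nonconstant solution that is periodic in $t$ and in
$x$ separately.
\end{cor}

\begin{proof}
All the hypotheses are open conditions on the state. In case (i), choose $\bar U$
close to $U_*$ with all $\chi_i(\bar U)$ rational. By the submersion theorem, there is
a smooth family $U_p$ with $U_0=\bar U$ whose speeds have the same cross-ratios as the
numbers $\lb_i+p_i$. For $n=3$, simply take $U_p=\bar U=U_*$. Let $M_p$ send
$\lambda_i(U_p)$ to $\lb_i+p_i$ for $i\le3$. M\"obius maps preserve cross-ratios, so
this is a tuning, and Theorem \ref{thm:main} applies.

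In case (ii), choose $\bar U$ close to $U_*$ with rational speeds. Take
$M_p=\mathrm{id}$ and obtain $U_p$ from the inverse function theorem. The solution is
then $V$ itself. Since $\cL^*\subset\mathbb Q^2$, the lattice $\cL$ contains nonzero
vectors on both axes.
\end{proof}

We give two examples. If $n=3$ and one family fails to be genuinely nonlinear at the
single state $U_*$, then \eqref{eq:strong} only asks that
$\Gamma_{123}\Gamma_{231}\Gamma_{312}\ne0$. Next, let $\delta\neq0$ and
\[
F=\nabla\Phi,\qquad
\Phi(u)=u_1u_2u_3+\sum_{j=1}^3\Big(\frac j2u_j^2+\frac\delta6u_j^3\Big).
\]
At the origin, $\Gamma_{jjj}=\delta$, $\Gamma_{123}=\Gamma_{231}=\Gamma_{312}=1$ and
$d\lambda_j=\delta\,du_j$. So part (ii) applies when $|\delta|^3<\kappa_0$. It then
applies to \emph{every} smooth flux that is $C^2$-close to $F$ near the origin. Thus
the existence of shock-free periodic solutions is stable under perturbation of the
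flux.

\section{Nonlinear strings, elasticity and magnetohydrodynamics}\label{sec:string}

We consider the fixed-end problem for $\mathbf y(t,x)\in\R^2$,
\begin{equation}\label{eq:wave}
\mathbf y_{tt}=\dx\nabla W(\mathbf y_x),\qquad
\mathbf y(t,0)=0,\quad\mathbf y(t,\pi)=(\pi\varsigma,0).
\end{equation}
The energy $W(w_1,w_2)$ is smooth near a point $(\varsigma_*,0)$ and is even in $w_2$.
Subscripts on $W$ denote derivatives. We assume that at this point
\begin{equation}\label{eq:W}
W_{11},W_{22}>0,\qquad W_{11}\ne W_{22},\qquad W_{122}\ne0,\qquad
W_{11}W_{122}\ne W_{22}W_{111}.
\end{equation}

In the variables $U=(w,u)=(\mathbf y_x,\mathbf y_t)$, the equation is \eqref{eq:cl}
with $F=(-u,-\nabla W)$. Let $\lambda_T^2$ and $\lambda_L^2$ be the eigenvalues of
$D^2W$, with $\lambda_T,\lambda_L>0$. Let $\mathbf e_T$ and $\mathbf e_L$ be smooth
unit eigenvectors, equal to $(0,1)$ and $(1,0)$ on the axis $w_2=0$. We label the
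families by
\[
(\lambda_1,\dots,\lambda_4)=(\lambda_T,-\lambda_T,\lambda_L,-\lambda_L),\qquad
\mathbf e_1=\mathbf e_2=\mathbf e_T,\quad \mathbf e_3=\mathbf e_4=\mathbf e_L .
\]
Then
\[
r_i=(\mathbf e_i,-\lambda_i\mathbf e_i),\qquad
l_i=\tfrac12(\mathbf e_i,-\mathbf e_i/\lambda_i),\qquad
\Gamma_{ijk}=\frac{D^3W[\mathbf e_i,\mathbf e_j,\mathbf e_k]}{2\lambda_i}.
\]
Write $i\mapsto i'$ for the permutation that exchanges $1$ with $2$ and $3$ with $4$.

\subsection{A standing wave train}

The last condition in \eqref{eq:W} says that $\lambda_T/\lambda_L$ has nonzero
derivative along the axis. So there are states $\bar U=((\bar\varsigma,0),0)$, with
$\bar\varsigma$ arbitrarily close to $\varsigma_*$, at which \eqref{eq:W} holds and
\[
\frac{\lb_L-\lb_T}{\lb_L+\lb_T}=\frac PQ,\qquad \gcd(P,Q)=1,\quad Q>|P|\ge2 .
\]
Let $\T$ be the torus on which $\varphi_1=x-\lb_Tt$ and $\varphi_2=x+\lb_Tt$ are angle
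coordinates modulo $2\pi$. It is resonant, because
\[
\varphi_3:=Q\varphi_1-P\varphi_2=(Q-P)(x-\lb_Lt),\qquad
\varphi_4:=Q\varphi_2-P\varphi_1=(Q-P)(x+\lb_Lt).
\]

On the axis, $W_{222}=W_{112}=0$. So the only coefficients that enter $E$ are
$\Gamma_{333}$, $\Gamma_{444}$, and those with index set $\{1,2,3\}$ or $\{1,2,4\}$.
The latter equal $W_{122}/(2\lb_i)$. In \eqref{eq:scale} take
\[
A_i=1,\quad C_i=-\frac{\theta W_{122}}{4\lb_i}\quad(i=1,2),\qquad
A_i=\theta,\quad C_i=-\frac{W_{122}}{4\theta\lb_i}\quad(i=3,4).
\]
Then $G_{ijk}=-2$ on both index sets, and
$G_{333}=G_{444}=-2\theta^2W_{111}/W_{122}$.

Consider the limiting array at $\theta=0$, and expand the $i$-th profile in cosines of
multiples of $\varphi_i$. The interacting triples of harmonics are $(kQ,k|P|,k)$ in
the families $(1,2,3)$ and $(k|P|,kQ,k)$ in the families $(1,2,4)$, for $k\ge1$. Put
$\hat c_i=1$ and
\[
\hat\sigma_i=\cos Q\varphi_i+\cos P\varphi_i\quad(i=1,2),\qquad
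\hat\sigma_i=\cos\varphi_i\quad(i=3,4).
\]
The six modes present here form the two triples with $k=1$, which are disjoint. None
of them belongs to a triple with $k\ge2$, since $Q>|P|$ and $|P|$ does not divide $Q$.
Hence $(\hat\sigma,\hat c)$ is a wave train. An element of the kernel of its
linearization has $\dot c=0$, vanishes on all other modes, and satisfies
\eqref{eq:three} on each of the two triples. So the train is nondegenerate.

Fix a small $\theta>0$ and apply Lemma \ref{lem:trains}(ii). The array $G$, the drifts
and the train above are invariant under $i\mapsto i'$ combined with $x\mapsto-x$. By
uniqueness, so is the perturbed train. Since $C_{i'}=-C_i$, part (iii) of the lemma
gives a nondegenerate train for $\Gamma$ with
\[
\sigma_{i'}(t,x)=\sigma_i(t,-x),\qquad c^0_{i'}=-c^0_i,\qquad \rho_{i'}=-\rho_i .
\]

\subsection{The boundary conditions}

The cross-ratio $\chi_4=(\lambda_L+\lambda_T)^2/(\lambda_L-\lambda_T)^2$ has nonzero
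derivative along the axis. As in Corollary \ref{cor:triad}, we get a tuning with
$U_p=((\varsigma_p,0),0)$, and both $\varsigma_p$ and $M_p$ are uniquely determined by
$p$. Put $p'_i:=-p_{i'}$. Cross-ratios are unchanged by $\lambda\mapsto-\lambda$ and
by the permutation $i\mapsto i'$. Hence
\[
U_{p'}=U_p,\qquad M_{p'}(\lambda)=-M_p(-\lambda).
\]
The lattice is invariant under $x\mapsto-x$, so in Lemma \ref{lem:div} we may take
$\nu_{i'}=-\nu_i$.

Define an involution $z\mapsto z'$ by
\[
v'_i(t,x)=v_{i'}(t,-x),\qquad\zeta'_i(t,x)=-\zeta_{i'}(t,-x),\qquad c'_i=-c_{i'} .
\]
It replaces $V=(w,u)(t,x)$ by $(w,-u)(t,-x)$. From \eqref{eq:P},
\[
\mathcal F_i(z')(t,x)=\mathcal F_{i'}(z)(t,-x),\qquad
\mathcal G_i(z')(t,x)=-\mathcal G_{i'}(z)(t,-x).
\]
The involution fixes $z^\eps$ and commutes with $S_N$. By the uniqueness in
Proposition \ref{prop:lin}, it fixes every Newton iterate, and hence the solution.

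It follows that $w$ is even in $x$, $u$ is odd in $x$, and $p'=p$. The M\"obius map
$M_p$ is then odd and close to the identity, so it is a dilation
$\lambda\mapsto\mathsf a_p\lambda$. Thus $V(t,\mathsf a_px)$ solves \eqref{eq:cl}, and
by scaling so does $(w,u):=V(t/\mathsf a_p,x)$. This solution is periodic in $t$ and
$2\pi$-periodic in $x$, so $u$ vanishes at $x=0$ and $x=\pi$.

Put $\mathbf y(t,x)=\int_0^xw(t,x')\,dx'$. Then $\mathbf y_t=u$. So $\mathbf y(t,\pi)$
is constant, and it equals $\pi\av w=(\pi\varsigma_p,0)$. The transverse strain is
$w_2=\eps(\sigma_1+\sigma_2)(t/\mathsf a_p,x)+o(\eps)$, and $\sigma_1+\sigma_2$ is
close to
\[
2\cos(Q\lb_Tt)\cos Qx+2\cos(P\lb_Tt)\cos Px .
\]
We have proved the following.

\begin{cor}\label{cor:string}
Assume \eqref{eq:W}, and let $m\ge2$ and $\delta>0$. There is a stretch $\varsigma$
with $|\varsigma-\varsigma_*|<\delta$ for which \eqref{eq:wave} has a time-periodic
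classical solution with
\[
\|\mathbf y-(\varsigma x,0)\|_{C^m(\R\times[0,\pi])}<\delta,
\]
whose transverse component is not constant in time.
\end{cor}

Here are three models that satisfy \eqref{eq:W}.

\emph{The elastic string.} Here $\nabla W(w)=N(|w|)w/|w|$, with $N,N'>0$. At
$(\varsigma,0)$ we have $W_{11}=N'$, $W_{22}=N/\varsigma$ and
$W_{122}=(W_{11}-W_{22})/\varsigma$. So \eqref{eq:W} says that $\varsigma N'/N$ is
different from $1$ and has nonzero derivative. This holds on an open dense set of
stretches unless $N$ is a power law on some interval, which gives the statement in the
introduction. For Hooke's law $N=\varsigma-1$, it holds for all $\varsigma>1$. When
$N''\ne0$, small purely longitudinal vibrations of the same string break down
\cite{La64}.

\emph{Isotropic elasticity.} Plane waves with one transverse component in an isotropic
hyperelastic slab obey \eqref{eq:wave}, and $W$ is even in the shear $w_2$. At the
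natural state, the first two conditions in \eqref{eq:W} hold when the Lam\'e constants
are positive. The other two are generic conditions on the third-order elastic
constants.

\emph{Isentropic magnetohydrodynamics.} Consider coplanar plane waves in the mass
coordinate, with constant longitudinal field $B_1\ne0$ and transverse field $B_2$. Let
$w_1$ be the specific volume and put $w_2=w_1B_2/B_1$. For the pressure law
$w_1^{-\gamma}$ with $\gamma>1$, the equations take the form \eqref{eq:wave} with
\[
W=\frac{w_1^{1-\gamma}}{\gamma-1}+\frac{B_1^2w_2^2}{2w_1}.
\]
On the axis, $W_{122}=-B_1^2/w_1^2$ and $W_{22}/W_{11}=B_1^2w_1^\gamma/\gamma$. So
\eqref{eq:W} holds whenever the Alfv\'en speed differs from the sound speed.
Arbitrarily close to any such state, a plasma of uniform entropy between two fixed
walls has standing waves that never form shocks.

\end{document}
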